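\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\DeclareMathOperator{\dom}{dom}
\newcommand{\tA}{{\mathbf A}}
\newcommand{\tB}{{\mathbf B}}
\newcommand{\tL}{{\mathbf L}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}

\title{The weakest consistency notion\\ for all the promise CSPs of bounded width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

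\begin{abstract}
Kozik [LICS'16] proved that Singleton Linear Arc Consistency (SLAC), and even $pq$ consistency, solves every CSP of bounded width. We prove this for every finite \emph{promise} CSP of bounded width, and we determine exactly how far the consistency can be weakened.

The limit is \emph{order consistency}, which asks for compatible linear orders on the subsets of the domains and is strictly weaker than $pq$ consistency. An instance over $\tA$ is order consistent if and only if it has a solution in $\tB$ for every promise template $(\tA,\tB)$ of bounded width. Consequently every promise CSP of bounded width has a polynomial-time search algorithm, and bounded width of promise templates is decidable. We show that deciding it is 2-NEXPTIME-complete. The proofs use Ramsey theory and no universal algebra.
\end{abstract}

\section{Introduction}

In the Constraint Satisfaction Problem over a finite relational structure $\tA$ one has to assign elements of $\tA$ to variables so that given tuples of variables land in given relations. The problem has \emph{bounded width} if it can be solved by propagating information about boundedly many variables at a time. This class was introduced by Feder and Vardi~\cite{FV} and characterized by Barto and Kozik~\cite{BK} and by Bulatov~\cite{Bul}.

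Once the class was known, attention turned to the amount of consistency that it requires. Barto~\cite{Barto} showed that $(2,3)$-minimality is always enough. Kozik~\cite{Kozik,KozikJ}, answering a question from~\cite{CDG}, replaced it with Singleton Linear Arc Consistency (SLAC) and with the weaker $pq$ consistency. Still weaker sufficient conditions were found by Brady~\cite{Brady} and, recently, by Yoshida~\cite{Yoshida}. All these proofs rely on the structure theory of finite algebras.

A \emph{promise} CSP~\cite{BG,BBKO} is given by two structures $\tA$ and $\tB$, the first mapping homomorphically to the second. The input is promised to have a solution in $\tA$, and we look for a solution in $\tB$. Ordinary CSPs are the case $\tA=\tB$. The definition of bounded width carries over: consistency is checked over $\tA$ and should guarantee a solution in $\tB$. The algebraic proofs do not carry over, since polymorphisms from $\tA$ to $\tB$ cannot be composed.

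Some of the theorems fail as well. Atserias and Dalmau~\cite{AD} showed that weak near unanimity polymorphisms of all large arities, which characterize bounded width of CSPs, are necessary but not sufficient for promise CSPs. Mottet~\cite{Mottet} found a promise CSP of bounded width which is not finitely tractable, so one cannot hope to apply Kozik's theorem to a finite structure lying between $\tA$ and $\tB$. For the basic linear and affine relaxations, Larrauri~\cite{Larrauri} proved that it is undecidable whether they solve a given promise CSP.

We show that Kozik's theorem nevertheless holds for all finite promise templates. We derive it from a stronger statement about a weaker notion, which we call \emph{order consistency}. This notion is optimal: every condition on instances which guarantees solutions for all the promise templates of bounded width implies it. Moreover, order consistent instances are those with a solution in a single finite structure $\tL(\tA)$. Thus $(\tA,\tB)$ has bounded width if and only if $\tL(\tA)\to\tB$, in the same way as the structure of nonempty subsets characterizes arc consistency~\cite{FV,DP}. The structure $\tL(\tA)$ is doubly exponential, and this cannot be avoided: recognizing promise templates of bounded width is 2-NEXPTIME-complete. For ordinary templates the same problem is NP-complete~\cite{CL}.

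Several ideas are borrowed. Order consistency is a tie-free relative of the \emph{vague solutions} of Brady~\cite[Chapter 3]{Brady}, who used total preorders on subsets, and a Ramsey argument, to solve instances over finite algebras of bounded width. Words whose letters are subsets of the domain describe singleton arc consistency in~\cite{CDG}, and Zhuk~\cite{Zhuk} applied the Hales--Jewett theorem to such words for promise templates. Turning an unsolvable instance into a more consistent unsolvable one is the strategy of~\cite{AD}. We carry it out with the partite construction of Ne\v{s}et\v{r}il and R\"odl~\cite{NR79,NR89} in place of random instances.

Section~\ref{sect:notions} defines the consistency notions and section~\ref{sect:main} states the results. Section~\ref{sect:ramsey} recalls the Ramsey theory we need. In section~\ref{sect:patterns} we show that the other notions imply order consistency. Section~\ref{sect:outline} reduces the main theorem to two propositions. Sections~\ref{sect:rigid} and~\ref{sect:hosts} prepare one tool for each of them, and sections~\ref{sect:fix} and~\ref{sect:pebble} prove them. Section~\ref{sect:meta} deals with the recognition problem.

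\section{Local consistency notions for promise CSPs}\label{sect:notions}

All structures are finite and nonempty, and have finitely many relations, each of positive arity. A \emph{template} is a pair $(\tA,\tB)$ of structures in the same signature with a homomorphism $\tA\to\tB$. An \emph{instance} consists of a finite set of variables and a finite family of constraints $((x_1,\dots,x_r),R)$, where $R$ is an $r$-ary relation symbol. Repetitions are allowed, both among the $x_i$ and among the constraints. A \emph{solution in $\tB$} maps the variables to $B$ and sends $(x_1,\dots,x_r)$ into $R^\tB$ for every constraint.

The consistency notions below refer only to $\tA$. We write $[n]=\{1,\dots,n\}$, and $\pi_i$ is the projection of a tuple to its $i$-th coordinate.

\subsection{Bounded width}

A \emph{$k$-strategy} is a nonempty family of partial maps from the variables to $A$ with the following properties. Every map is defined on at most $k$ variables and satisfies the constraints whose variables all lie in its domain. The family is closed under restrictions. Every map defined on fewer than $k$ variables extends, within the family, to any further variable.

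A template $(\tA,\tB)$ has \emph{bounded width} if, for some $k$, every instance with a $k$-strategy has a solution in $\tB$~\cite{BBKO,AD}.

\subsection{SLAC and $pq$ consistency}

The variables and the constraints of an instance are its \emph{nodes}. A \emph{subinstance} $D$ consists of nonempty sets $D_x\subseteq A$ for the variables and $D_C\subseteq R^\tA$ for the constraints $C=((x_1,\dots,x_r),R)$, such that $\pi_i(D_C)=D_{x_i}$ for all $i$. So our subinstances are always arc consistent.

A \emph{step} $(i,C,j)$ leads from the $i$-th to the $j$-th variable of $C$. For $S\subseteq D_{x_i}$ put
\[
S+(i,C,j)=\pi_j\bigl(D_C\cap\pi_i^{-1}(S)\bigr).
\]
A \emph{pattern} $p$ is a possibly empty sequence of steps, each starting where the previous one ends, and $S+p$ is computed step by step. A \emph{cycle at $x$} is a pattern from $x$ to $x$. Concatenation is written additively. Following~\cite{Kozik}, we call $D$
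\begin{itemize}
\item a \emph{SLAC subinstance} if $a\in\{a\}+p$ for every variable $x$, every $a\in D_x$ and every cycle $p$ at $x$;
\item a \emph{$pq$ subinstance} if for every variable $x$, every $a\in D_x$ and all cycles $p,q$ at $x$ there is $j\ge0$ with $a\in\{a\}+j(p+q)+p$.
\end{itemize}
Taking $j=0$ shows that SLAC subinstances are $pq$ subinstances. The SLAC algorithm~\cite[sections 2.6 and 5.1]{Kozik} runs in polynomial time. It returns a SLAC subinstance if there is one, and otherwise derives a contradiction.

\subsection{Order consistency}

A \emph{list over} a finite set $X$ is an enumeration, without repetitions, of all the nonempty subsets of some nonempty $S\subseteq X$, in which every set comes before its proper subsets. Its first entry is $S$, which we call the \emph{head}. Let $L(X)$ be the set of lists over $X$.

Given $\pi\colon X\to Y$ and $\lambda\in L(X)$ with head $S$, we obtain $\pi(\lambda)$ by applying $\pi$ to every entry and keeping only the first occurrence of each set. The first entry mapped onto a set $T$ is $S\cap\pi^{-1}(T)$, so
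\begin{equation}\label{eq:order}
T\text{ precedes }T'\text{ in }\pi(\lambda)
\iff
S\cap\pi^{-1}(T)\text{ precedes }S\cap\pi^{-1}(T')\text{ in }\lambda .
\end{equation}
Hence $\pi(\lambda)$ is a list with head $\pi(S)$. This action respects composition of maps.

\begin{definition}
An \emph{ordering} of an instance consists of lists $\lambda_x\in L(A)$ for the variables and $\lambda_C\in L(R^\tA)$ for the constraints $C=((x_1,\dots,x_r),R)$, such that $\pi_i(\lambda_C)=\lambda_{x_i}$ for all $i$. An instance is \emph{order consistent} if it has an ordering.
\end{definition}

The heads of an ordering form a subinstance. Let $\tL(\tA)$ be the structure with universe $L(A)$ and relations
\[
R^{\tL(\tA)}=\{(\pi_1(\lambda),\dots,\pi_r(\lambda)):\lambda\in L(R^\tA)\}.
\]
It is a free structure in the sense of~\cite{BBKO}. An instance is order consistent exactly when it has a solution in $\tL(\tA)$. Sending $a$ to the one-entry list $(\{a\})$ is a homomorphism $\tA\to\tL(\tA)$.

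We will see that an instance with a $pq$ subinstance is order consistent. The converse fails.

\begin{example}
Let $A=\{0,1,2,3\}$ and $R^\tA=\{01,10,02,23,30\}$, and consider the single constraint $C=((x,x),R)$. Give the five pairs the weights $103,100,10,12,14$, and let $\lambda_C$ list the nonempty subsets of $R^\tA$ by decreasing weight. The two projections give $0,1,2,3$ the weights $113,100,12,14$ and $114,103,10,12$. In both cases the projected list is
\[
0123,\ 013,\ 012,\ 01,\ 023,\ 03,\ 123,\ 02,\ 13,\ 0,\ 12,\ 1,\ 23,\ 3,\ 2,
\]
so the instance is order consistent.

In a subinstance, $D_C$ is the $2$-cycle, the $3$-cycle or all of $R^\tA$. Let $p=(1,C,2)$ and $q=(2,C,1)$. In the first case $\{0\}+p=\{1\}$ and $\{1\}+q=\{0\}$. In the other two $\{2\}+p=\{3\}$ and $\{3\}+q=\{2\}$. Thus there is no $pq$ subinstance.
\end{example}

\section{Promise CSP and the main theorem}\label{sect:main}

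We begin with the consequence which is closest to~\cite{Kozik}. For $\tA=\tB$ it contains the main result of that paper.

\begin{corollary}\label{cor:slac}
Let $(\tA,\tB)$ be a template of bounded width. If an instance has a $pq$ subinstance, in particular if SLAC derives no contradiction on it, then it has a solution in $\tB$. For a fixed template, a solution can be computed from the subinstance in linear time.
\end{corollary}

The main theorem weakens the hypothesis on the instance.

\begin{theorem}\label{thm:main}
The following are equivalent for every template $(\tA,\tB)$:
\begin{enumerate}
\item $(\tA,\tB)$ has bounded width;
\item every order consistent instance has a solution in $\tB$;
\item $\tL(\tA)\to\tB$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:slac}]
Proposition~\ref{prop:pq} turns the subinstance, in linear time, into a solution in $\tL(\tA)$. Compose it with a fixed homomorphism $\tL(\tA)\to\tB$.
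\end{proof}

The hypothesis in item 2 cannot be relaxed for any $\tA$, not even by a single instance.

\begin{corollary}\label{cor:optimal}
An instance is order consistent over $\tA$ if and only if it has a solution in every $\tB$ such that $(\tA,\tB)$ is a template of bounded width.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{thm:main}. For the other take $\tB=\tL(\tA)$. This template satisfies item 3, so it has bounded width.
\end{proof}

This optimality is relative to promise templates; we do not claim it for the smaller class of ordinary ones. Item 3 also makes bounded width decidable, and the resulting algorithm is essentially the best possible.

\begin{theorem}\label{thm:meta}
Deciding whether a template, with relations given as sets of tuples, has bounded width is 2-NEXPTIME-complete. Hardness holds already for relations of arity at most three.
\end{theorem}

In particular, by the nondeterministic time hierarchy theorem, no structure computable from $\tA$ in exponential time can replace $\tL(\tA)$ in item 3.

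The substance of Theorem~\ref{thm:main} is the implication from 1 to 2. We take an order consistent instance with no solution in $\tB$ and build, for every $k$, a larger instance which has a $k$-strategy and still has no solution in $\tB$. Ramsey theorems are responsible for the second property.

\section{Ramsey notions and tools}\label{sect:ramsey}

\subsection{Two classical theorems}

A surjection $f\colon X\to Y$ of finite linearly ordered sets is \emph{rigid} if the map $y\mapsto\min f^{-1}(y)$ is increasing. Compositions of rigid surjections are rigid.

\begin{theorem}[Graham and Rothschild~\cite{GR}]\label{thm:GR}
For all positive integers $c$ and $p\le m$ there is $n$ such that for every $c$-coloring of the rigid surjections $[n]\to[p]$ there is a rigid surjection $h\colon[n]\to[m]$ for which all the maps $g\circ h$, with $g\colon[m]\to[p]$ a rigid surjection, have the same color.
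\end{theorem}

Let $Q$ be a finite set with at least two elements. A \emph{$Q$-hypergraph} consists of a finite set $W$ of vertices and a finite family of injective maps $\ell\colon Q\to W$, called \emph{lines}. It is \emph{$c$-Ramsey} if every $c$-coloring of the vertices is constant on some line. We also regard it as an instance with one relation symbol of arity $|Q|$, whose constraints are the lines.

The \emph{cube} $Q^N$ has a line for every word in $(Q\cup\{*\})^N$ with at least one star. This line sends $q$ to the result of replacing all the stars by $q$.

\begin{theorem}[Hales and Jewett~\cite{HJ}]\label{thm:HJ}
For all $Q$ and $c$, some cube $Q^N$ is $c$-Ramsey.
\end{theorem}

\subsection{Lifts and the partite construction}\label{sect:partite}

A \emph{lift} of an instance $\I$ is an instance $\J$ with a map $\varphi$ from the nodes of $\J$ to the nodes of $\I$, which sends variables to variables and each constraint $((v_1,\dots,v_r),R)$ to a constraint $((\varphi(v_1),\dots,\varphi(v_r)),R)$. A node $u$ lies \emph{over} $\varphi(u)$, and the \emph{fiber} of a variable $y$ is $\varphi^{-1}(y)$. A lift of a lift is a lift. Subinstances and orderings of $\I$ pull back to $\J$ by $D_u=D_{\varphi(u)}$ and $\lambda_u=\lambda_{\varphi(u)}$, and we keep their names.

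Let $\cP$ be a lift of $\I$, let $Q$ be the fiber of $y$ in $\cP$, and let $H$ be a $Q$-hypergraph. To form the \emph{amalgam} $\cP[H]$, take the vertices of $H$ and, for every line $\ell$, a fresh copy $\cP_\ell$ of $\cP$ in which each $q\in Q$ is identified with $\ell(q)$. The remaining nodes of $\cP_\ell$, which include all its constraints, form its \emph{interior}. The amalgam is a lift of $\I$ in which the fiber of $y$ is the vertex set of $H$.

The \emph{partite construction over $\I$ for $c$ colors}~\cite{NR79,NR89} is the following sequence of lifts. The lift $\cP_0$ has one constraint over each constraint of $\I$, with a fresh variable in every position. It also has two unconstrained variables over each variable of $\I$, so that no fiber is too small. If $y_1,\dots,y_e$ are the variables of $\I$, then $\cP_t=\cP_{t-1}[H_t]$, where $Q_t$ is the fiber of $y_t$ in $\cP_{t-1}$ and $H_t$ is any $c$-Ramsey $Q_t$-hypergraph.

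\begin{fact}\label{fact:partite}
If $c\ge|B|$ and $\I$ has no solution in $\tB$, then neither has $\cP_e$. If $\I$ is a $c$-Ramsey hypergraph, then so is $\cP_e$.
\end{fact}

\begin{proof}
Color the variables of $\cP_e$ with $c$ colors. A monochromatic line of $H_e$ selects a copy of $\cP_{e-1}$ in which the fiber of $y_e$ is monochromatic. Inside it select a copy of $\cP_{e-2}$ in the same way, and so on. We arrive at a copy of $\cP_0$ in which every fiber is monochromatic. Give each variable of $\I$ the color of its fiber. Every constraint of $\I$ now carries the same tuple of colors as some constraint over it. Both statements follow.
\end{proof}

\section{Patterns and orderings}\label{sect:patterns}

Here we prove that order consistency follows from the other notions of section~\ref{sect:notions}. The first observation is standard.

\begin{fact}\label{fact:strategy}
Let $r\ge1$ bound the arities of $\tA$. An instance with an $(r+1)$-strategy has a SLAC subinstance.
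\end{fact}

\begin{proof}
For a $k$-strategy with $k\ge r$, the values and the tuples which its members give to variables and constraints form a subinstance. Let $D$ be this subinstance for the given strategy $\cH$, and let $a\in D_x$. The maps $h$ on at most $r$ variables with $h\cup\{x\mapsto a\}\in\cH$ form an $r$-strategy. It yields a subinstance $D'$ contained in $D$ with $D'_x=\{a\}$. For a cycle $p$ at $x$, the set $\{a\}+p$ computed in $D'$ is nonempty, so it equals $\{a\}$. Hence $a\in\{a\}+p$ in $D$.
\end{proof}

The second uses strongly connected components in the manner of the 2-SAT algorithm of~\cite{APT}.

\begin{proposition}\label{prop:pq}
Every $pq$ subinstance $D$ is the family of heads of an ordering. For fixed $\tA$ the ordering can be computed in linear time.
\end{proposition}

\begin{proof}
Consider the digraph on the pairs $(u,S)$, where $u$ is a node and $\emptyset\ne S\subseteq D_u$. It has an arc from $(u,S)$ to $(u,S')$ when $S\subseteq S'$. If $x_i$ is the $i$-th variable of $C$, it also has arcs in both directions between $(x_i,T)$ and $(C,D_C\cap\pi_i^{-1}(T))$.

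If a directed walk enters $C$ from $(x_i,T)$ and next leaves it to $(x_j,T')$, then $T+(i,C,j)\subseteq T'$. So if $(x,T)$ and $(x,T')$ lie in one strongly connected component, there are cycles $p,q$ at $x$ with $T+p\subseteq T'$ and $T'+q\subseteq T$. For $a\in T$ and a suitable $j$ we get $a\in\{a\}+j(p+q)+p\subseteq T'$. By symmetry $T=T'$.

Number the components injectively so that the numbers never decrease along an arc. Let $\lambda_u$ enumerate the nonempty subsets $S$ of $D_u$ by decreasing number of $(u,S)$, with ties broken by decreasing size and then arbitrarily. This is a list. At a variable there are no ties, and the pairs $(x_i,T)$ and $(C,D_C\cap\pi_i^{-1}(T))$ have the same number. Therefore $\pi_i(\lambda_C)=\lambda_{x_i}$ by~\eqref{eq:order}. The digraph has linear size, which gives the running time.
\end{proof}

\section{Main theorem and outline of the proof}\label{sect:outline}

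Our induction needs a sturdier kind of strategy. An \emph{assignment} is a partial map $h$ on the nodes of an instance, with $h(x)\in A$ for variables and $h(C)\in R^\tA$ for constraints $C=((x_1,\dots,x_r),R)$, such that $\pi_i(h(C))=h(x_i)$ whenever both sides are defined. When we write $h\cup\{v\mapsto a\}$ and $v\in\dom h$, it is understood that $a=h(v)$.

\begin{definition}
Let $k\ge1$. A \emph{$k$-system} is a nonempty family $\cH$ of assignments, each defined on at most $k$ nodes, which is closed under restrictions and satisfies the following.
\begin{enumerate}
\item[(S1)] The sets $\{h(u):h\in\cH,\ u\in\dom h\}$ of \emph{values} of the nodes $u$ form a subinstance.
\item[(S2)] Let $h\in\cH$, let $\dom h$ be the disjoint union of sets $V_1,V_2$ with fewer than $k$ nodes each, and let $v\notin\dom h$. Then there is $a$ such that $h|_{V_j}\cup\{v\mapsto a\}\in\cH$ for both $j=1,2$.
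\end{enumerate}
The system is \emph{within} a subinstance $D$ if the values of every node $u$ lie in $D_u$.
\end{definition}

With $V_2=\emptyset$, condition (S2) says that members defined on fewer than $k$ nodes extend to any node. For $k\ge2$ this implies (S1). In (S2) the nodes do not have to be distinct, in the following sense.

\begin{fact}\label{fact:pull}
Let $\cH$ be a $k$-system. Let $V_1,V_2$ be disjoint sets with $|V_1|,|V_2|<k$ and $|V_1\cup V_2|\le k$, and let $\rho$ map $V_1\cup V_2$ to nodes. For every $g\in\cH$ defined on $\rho(V_1\cup V_2)$ and every node $w$ there is $c$ such that $g|_{\rho(V_j)}\cup\{w\mapsto c\}\in\cH$ for $j=1,2$.
\end{fact}

\begin{proof}
Restrict $g$ to $\rho(V_1\cup V_2)$. If $w\in\dom g$, take $c=g(w)$. If $|\dom g|<k$, extend $g$ to $w$. Otherwise $\rho$ is injective and (S2) applies.
\end{proof}

It follows that a $k$-system $\cH$ pulls back to a $k$-system on any lift. The pullback consists of the maps $g\circ\varphi|_U$ with $|U|\le k$ and $g\in\cH$ defined on $\varphi(U)$.

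We fix the template $(\tA,\tB)$ and call an instance \emph{unsolvable} if it has no solution in $\tB$. The following is the technical form of the main theorem.

\begin{theorem}\label{thm:tech}
Let $\I$ be an unsolvable instance which has an ordering with heads $D$. For every $k\ge1$, some unsolvable lift of $\I$ has a $k$-system within $D$.
\end{theorem}

The proof alternates between two constructions. The first one makes it possible to fix the value of any variable without losing order consistency.

\begin{proposition}\label{prop:fix}
Let $\I$ be an unsolvable instance which has an ordering with heads $D$. Then some unsolvable lift $\J$ of $\I$ has orderings $\lambda^1,\dots,\lambda^n$, with heads contained in $D$, such that for every variable $v$ of $\J$ and every $b\in D_v$ some $\lambda^\sigma_v$ has head $\{b\}$.
\end{proposition}

The second one trades the ability to fix a value for one more node, or pebble.

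\begin{proposition}\label{prop:pebble}
Let $D$ be a subinstance of an unsolvable instance $\I$. Let $\cH_1,\dots,\cH_n$ be $k$-systems within $D$ such that, for every variable $y$ and every $b\in D_y$, the only value of $y$ in some $\cH_\sigma$ is $b$. Then some unsolvable lift of $\I$ has a $(k+1)$-system within $D$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
We use induction on $k$, for all instances and orderings at once. For $k=1$ take $\I$ itself and all the assignments within $D$ on at most one node.

Assume the statement for $k$, and let $\J_0$ and $\lambda^1,\dots,\lambda^n$ come from Proposition~\ref{prop:fix}. For $\sigma=1,\dots,n$ apply the induction hypothesis to $\J_{\sigma-1}$ and the pullback of $\lambda^\sigma$. This gives an unsolvable lift $\J_\sigma$ of $\J_{\sigma-1}$ with a $k$-system within the heads of $\lambda^\sigma$. Pull all these systems back to $\J_n$. They are within $D$, and if $\lambda^\sigma_v$ has head $\{b\}$, then $b$ is the only value of $v$ in the $\sigma$-th system. So Proposition~\ref{prop:pebble} applies to $\J_n$ and gives the statement for $k+1$.
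\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Items 2 and 3 are equivalent, because order consistent instances are those with a solution in $\tL(\tA)$, and $\tL(\tA)$ can itself be read as such an instance. Item 2 implies item 1 by Fact~\ref{fact:strategy} and Proposition~\ref{prop:pq}.

Suppose that item 2 fails, and let $k\ge1$. Theorem~\ref{thm:tech} provides an unsolvable instance with a $(k+1)$-system. Take the members of the system whose domain consists of at most $k$ variables. Each of them extends to any constraint, so it satisfies the constraints inside its domain. They therefore form a $k$-strategy. As $k$ was arbitrary, item 1 fails.
\end{proof}

\section{Tools: rigid maps between lists}\label{sect:rigid}

A list $\lambda$ with head $X$ linearly orders the nonempty subsets of $X$, earlier entries being smaller. It therefore also orders $L(X)$, lexicographically. Two different lists do differ at some position, since the head determines the length.

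\begin{proposition}\label{prop:rigid}
Let $\pi\colon X\to Y$ be onto and let $\lambda$ be a list with head $X$. Order $L(X)$ using $\lambda$, and $L(Y)$ using $\pi(\lambda)$. Then $\alpha\mapsto\pi(\alpha)$ is a rigid surjection from $L(X)$ to $L(Y)$.
\end{proposition}

\begin{proof}
For $\beta=(T_1,\dots,T_m)\in L(Y)$ we write down a sequence $\hat\beta$ greedily. Suppose that the images of the sets written so far are $T_1,\dots,T_j$, where initially $j=0$. Call $U\subseteq X$ \emph{available} if it has not been written and $\pi(U)=T_i$ for some $i\le j+1$. Write the available set which comes first in $\lambda$. Stop when no set is available.

While $j<m$, the set $\pi^{-1}(T_{j+1})$ is available. So $\hat\beta$ enumerates all the nonempty subsets of $\pi^{-1}(T_1)$. Suppose that $U$ is available, $U\subsetneq U'\subseteq\pi^{-1}(T_1)$, and $U'$ has not been written. Then $\pi(U')$ comes no later than $\pi(U)$ in $\beta$, so $U'$ is available too, and it precedes $U$ in $\lambda$. Hence $\hat\beta$ is a list, and by construction $\pi(\hat\beta)=\beta$.

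If $\pi(\alpha)=\beta$, then every entry of $\alpha$ is available after the preceding entries have been written. Thus $\hat\beta$ is the least preimage of $\beta$.

It remains to show that $\beta<\gamma$ implies $\hat\beta<\hat\gamma$. Let $\beta$ and $\gamma$ agree on exactly the first $j$ entries, let $T$ and $T'$ be their next entries, and put $U=\pi^{-1}(T)$. In $\lambda$ the set $U$ is the first one with image $T$ and, by~\eqref{eq:order}, it precedes every set with image $T'$. The two greedy runs coincide until $j$ images have appeared. After that, as long as the run for $\beta$ writes a set preceding $U$, the run for $\gamma$ writes the same set. Eventually the run for $\beta$ writes $U$. At that moment every set available for $\gamma$ comes after $U$, so $\hat\beta<\hat\gamma$.
\end{proof}

\section{Tools: hypergraphs which contract to trees}\label{sect:hosts}

A \emph{$Q$-tree} is a $Q$-hypergraph with at least one line whose incidence graph, on vertices and lines, is a tree. A \emph{contraction} of a $Q$-hypergraph $H$ is a map $\theta$ from its vertices to the vertices of a $Q$-tree $T$ such that, for every line $\ell$ of $H$, the map $\theta\circ\ell$ is either a line of $T$ or constant. In the first case $\ell$ is \emph{kept}. In the second it is \emph{collapsed}, and $\theta(\ell)$ denotes the constant.

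\begin{proposition}\label{prop:hosts}
For all $Q$, $c$ and $k\ge1$ there is a $c$-Ramsey $Q$-hypergraph in which every set of at most $k$ lines is kept by some contraction.
\end{proposition}

\begin{proof}
For $k=1$ take a cube from Theorem~\ref{thm:HJ}. The $i$-th coordinate is a contraction onto a single line, and it keeps the lines with a star in position $i$.

Let $k\ge2$ and let $G$ be a hypergraph which works for $k-1$. Run the partite construction over $G$ for $c$ colors, taking a cube for every $H_t$. The last hypergraph is $c$-Ramsey by Fact~\ref{fact:partite}. We show that in every $\cP_t$ any set of at most $k$ lines is kept by a contraction. The lines of $\cP_0$ are disjoint, so they can all be mapped onto one line.

Assume the property for $\cP=\cP_{t-1}$. Let $F$ be the fiber of $y=y_t$ in $\cP$, so that $\cP_t=\cP[F^N]$. The copies $\cP_w$ of $\cP$ are indexed by the words $w$ over $F\cup\{*\}$ which contain a star. Choose at most $k$ lines of $\cP_t$.

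Suppose first that they all lie in one copy $\cP_w$, and pick $i$ with $w_i=*$. Map $\cP_t$ to $\cP$ as follows. A vertex of the cube goes to its $i$-th coordinate. A copy $\cP_{w'}$ goes isomorphically onto $\cP$ if $w'_i=*$, and to the single vertex $w'_i$ otherwise. These rules agree on the cube. Every line is mapped onto a line or to a vertex, and the chosen ones are mapped onto lines. Compose this map with a contraction of $\cP$ which keeps their images.

Otherwise every copy $\cP_w$ contains at most $k-1$ of the chosen lines. Let $\theta_w$ be a contraction of $G$ to a tree $T_w$ which keeps their images under $\varphi$. Take disjoint copies of the trees $T_w$ and identify all the vertices $\theta_w(y)$. The result is a $Q$-tree. Map the cube to the common vertex, and each $\cP_w$ to $T_w$ by $\theta_w\circ\varphi$. This is a contraction which keeps the chosen lines.
\end{proof}

\section{Fixing a value}\label{sect:fix}

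In this section we prove Proposition~\ref{prop:fix}. Let $\lambda$ be the given ordering of $\I$. For every node $u$ order $L(D_u)$ using $\lambda_u$. By Proposition~\ref{prop:rigid}, if $x_i$ is the $i$-th variable of $C$, then $\pi_i\colon L(D_C)\to L(D_{x_i})$ is a rigid surjection.

Let $m=\max_u|L(D_u)|$. Applying Theorem~\ref{thm:GR} once for each variable of $\I$, we find $n$ with the following property.
\begin{quote}
If, for every variable $x$, the rigid surjections $[n]\to L(D_x)$ are colored by elements of $B$, then there is a rigid surjection $h\colon[n]\to[m]$ such that for each $x$ all the maps $g\circ h$, with $g\colon[m]\to L(D_x)$ a rigid surjection, have the same color.
\end{quote}

The nodes of $\J$ over a node $u$ are the pairs $(u,w)$, where $w\colon[n]\to L(D_u)$ is a rigid surjection. For $C=((x_1,\dots,x_r),R)$, the node $(C,w)$ is the constraint
\[
\bigl(\,((x_1,\pi_1\circ w),\dots,(x_r,\pi_r\circ w)),\ R\,\bigr).
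\]
This makes sense because each $\pi_i\circ w$ is rigid. For $\sigma\in[n]$ put $\lambda^\sigma_{(u,w)}=w(\sigma)$. By the definition of the constraints, $\lambda^\sigma$ is an ordering of $\J$, and its heads are contained in $D$. If $b\in D_x$, then the surjection $w$ takes the value $(\{b\})$ at some $\sigma$, so $\lambda^\sigma_{(x,w)}$ has head $\{b\}$.

Suppose that $\J$ has a solution $\chi$ in $\tB$. Choose $h$ for the colorings $w\mapsto\chi(x,w)$, and let $s(x)$ be the common value of $\chi(x,g\circ h)$. For a constraint $C$ as above take any rigid surjection $g\colon[m]\to L(D_C)$. The $i$-th variable of $(C,g\circ h)$ is $(x_i,(\pi_i\circ g)\circ h)$, and $\chi$ sends it to $s(x_i)$. Hence $(s(x_1),\dots,s(x_r))\in R^\tB$. So $s$ is a solution of $\I$ in $\tB$, a contradiction. This proves Proposition~\ref{prop:fix}.

\section{Adding a pebble}\label{sect:pebble}

In this section we prove Proposition~\ref{prop:pebble}. Let $D^\sigma$ be the subinstance formed by the values of $\cH_\sigma$. On any lift of $\I$, the members of the pullback of $\cH_\sigma$ are called \emph{$\sigma$-assignments}. They form a $k$-system.

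Call a lift \emph{good} if it has a $(k+1)$-system $\cG$ within $D$ such that
\begin{itemize}
\item[$(\star)$] for every $\sigma$, every $\sigma$-assignment $h$ and every node $v$ there is $a\in D^\sigma_v$ with $h\cup\{v\mapsto a\}\in\cG$.
\end{itemize}
Such a $\cG$ contains all the $\sigma$-assignments. In particular it contains $\{v\mapsto b\}$ for every variable $v$ and every $b\in D_v$.

Run the partite construction over $\I$ for $|B|$ colors, taking each $H_t$ from Proposition~\ref{prop:hosts} with $k+1$ in place of $k$. The last lift is unsolvable by Fact~\ref{fact:partite}. So it suffices to show that every $\cP_t$ is good.

\subsection{The first lift is good}

Let $\cG$ consist of the restrictions, to at most $k+1$ nodes, of the everywhere defined assignments of $\cP_0$ within $D$. We show that every $\sigma$-assignment $h$ extends to an everywhere defined assignment within $D^\sigma$. Then $\cG$ is nonempty, so it is a $(k+1)$-system, and $(\star)$ holds.

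The constraints of $\cP_0$ have no shared or repeated variables. It is therefore enough to find, for each constraint $C$, a tuple in $D^\sigma_C$ which agrees with $h$. If $C\in\dom h$, take $h(C)$. Otherwise let $V$ be the set of variables of $C$ in $\dom h$. If $|V|\le1$, use (S1). If $|V|\ge2$, split $V$ into two nonempty parts and apply (S2) to the $\sigma$-assignment $h|_V$ and the node $C$.

\subsection{Amalgams along trees are good}

\begin{claim}\label{claim:wedge}
If two good lifts $\J_1,\J_2$ have exactly one node in common, a variable $o$ lying over the same variable in both, then their union is good.
\end{claim}

\begin{proof}
Let $\cG_1,\cG_2$ be the two systems. A \emph{link} of a partial map $h$ is a value $b$ such that, for $j=1,2$, the restriction of $h\cup\{o\mapsto b\}$ to $\J_j$ belongs to $\cG_j$. Let $\cG$ consist of $\cG_1$, $\cG_2$ and all the maps on at most $k+1$ nodes which have a link. These are assignments within $D$, and $\cG$ is closed under restrictions. In checking (S2) and $(\star)$ we may assume that $v$ is a node of $\J_1$.

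Let $h,V_1,V_2,v$ be as in (S2). If $h\in\cG_1$, use (S2) in $\cG_1$. If $h\in\cG_2$ and $o\notin\dom h$, then (S2) in $\cG_2$ gives $b$ with $h|_{V_j}\cup\{o\mapsto b\}\in\cG_2$ for both $j$. Choose $a$ with $\{o\mapsto b\}\cup\{v\mapsto a\}\in\cG_1$. Then $b$ is a link of both maps $h|_{V_j}\cup\{v\mapsto a\}$.

In the remaining cases $h$ has a link $b$; if $h\in\cG_2$ and $o\in\dom h$, it is $h(o)$. Let $\rho$ fix $\J_1$ and send all of $\J_2$ to $o$. Let $g\in\cG_1$ be the restriction of $h\cup\{o\mapsto b\}$ to $\J_1$. Fact~\ref{fact:pull} gives $a$ with $g|_{\rho(V_j)}\cup\{v\mapsto a\}\in\cG_1$ for both $j$. If $V_j$ lies in $\J_1$, this map is $h|_{V_j}\cup\{v\mapsto a\}$. If not, then $o\in\rho(V_j)$ and $b$ is a link of $h|_{V_j}\cup\{v\mapsto a\}$. This proves (S2).

For $(\star)$ let $h$ be a $\sigma$-assignment. If its domain lies in $\J_1$, use $(\star)$ in $\J_1$. Otherwise we find $b$ such that $h\cup\{o\mapsto b\}$ restricts to a $\sigma$-assignment $g$ on $\J_1$ and to a member of $\cG_2$ on $\J_2$:
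\begin{itemize}
\item if $o\in\dom h$, take $b=h(o)$;
\item if $o\notin\dom h$ and $\dom h$ lies in $\J_2$, apply $(\star)$ in $\J_2$ to $h$ and $o$;
\item if $o\notin\dom h$ and $\dom h$ meets both lifts, then both its parts have fewer than $k$ nodes, and (S2) for $\sigma$-assignments applies.
\end{itemize}
Now $(\star)$ in $\J_1$ gives $a\in D^\sigma_v$ with $g\cup\{v\mapsto a\}\in\cG_1$, and $b$ is a link of $h\cup\{v\mapsto a\}$.
\end{proof}

A $Q$-tree can be built line by line, each new line meeting the earlier ones in a single vertex. So if $\cP$ is good, $Q$ is a fiber of $\cP$ and $T$ is a $Q$-tree, then $\cP[T]$ is good.

\subsection{The next lift is good}

Let $\cP$ be good and let $Q$ be the fiber of $y$. Let $H$ be a $Q$-hypergraph in which every set of at most $k+1$ lines is kept by a contraction. We show that $\cP[H]$ is good. For $b\in D_y$ fix an index $\sigma(b)$ with $D^{\sigma(b)}_y=\{b\}$. The idea is to play on a tree to which $H$ contracts. On a collapsed copy of $\cP$ the whole fiber of $y$ receives one value $b$, and there we follow $\cH_{\sigma(b)}$.

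For every contraction $\theta$ of $H$ to a tree $T$, fix a system $\cG_\theta$ which shows that $\cP[T]$ is good. A node of $\cP[H]$ is \emph{hidden} by $\theta$ if it lies in the interior of $\cP_\ell$ for a collapsed line $\ell$, and is \emph{visible} otherwise. Define a map $\rho_\theta$ from the nodes of $\cP[H]$ to the nodes of $\cP[T]$. It agrees with $\theta$ on the vertices of $H$. If $\ell$ is kept, it maps $\cP_\ell$ isomorphically onto $\cP_{\theta\circ\ell}$. If $\ell$ is collapsed, it sends all of $\cP_\ell$ to $\theta(\ell)$. A visible node lies over the same node of $\I$ as its image.

Let $\cG$ consist of the maps $h$, on sets $U$ of at most $k+1$ nodes, which have a \emph{witness}. A witness is a pair $(\theta,g)$, where $g\in\cG_\theta$ is defined at least on $\rho_\theta(U)$, such that:
\begin{enumerate}
\item[(W1)] $h(u)=g(\rho_\theta(u))$ for every visible $u\in U$;
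\item[(W2)] if $\ell$ is collapsed and $U$ meets the interior of $\cP_\ell$, then the restriction of $h$ to this interior is a $\sigma(b)$-assignment, where $b=g(\theta(\ell))$.
\end{enumerate}
The family $\cG$ is closed under restrictions and its values are within $D$.

\begin{claim}
The members of $\cG$ are assignments.
\end{claim}

\begin{proof}
Let $h$ have a witness $(\theta,g)$ and be defined on a constraint $C$ of $\cP_\ell$ and on its $i$-th variable $x$. If $\ell$ is kept, then $\pi_i(h(C))=h(x)$ by (W1). If $\ell$ is collapsed and $x$ is in the interior, this follows from (W2). If $\ell$ is collapsed and $x$ is a vertex of $H$, then $h(x)=g(\theta(\ell))=b$ by (W1), while (W2) gives $\pi_i(h(C))\in D^{\sigma(b)}_y=\{b\}$.
\end{proof}

\begin{claim}\label{claim:star}
The family $\cG$ satisfies $(\star)$. In particular it is nonempty.
\end{claim}

\begin{proof}
Let $h=f\circ\varphi|_U$ with $f\in\cH_\sigma$ and $|U|\le k$, and let $v$ be a node. The set $U\cup\{v\}$ meets at most $k+1$ interiors, so some contraction $\theta$ leaves all of it visible. The same $f$ defines a $\sigma$-assignment of $\cP[T]$ with domain $\rho_\theta(U)$. By $(\star)$ in $\cP[T]$ it extends to $g\in\cG_\theta$ with $a=g(\rho_\theta(v))\in D^\sigma_v$. The pair $(\theta,g)$ is a witness for $h\cup\{v\mapsto a\}$.
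\end{proof}

\begin{claim}
The family $\cG$ satisfies (S2) with $k+1$ in place of $k$.
\end{claim}

\begin{proof}
Let $h$ have a witness $(\theta,g)$. Let its domain $U$ be the disjoint union of $V_1$ and $V_2$, each with at most $k$ nodes, and let $v\notin U$.

Suppose first that $v$ is visible, or is hidden in an interior disjoint from $U$. By Fact~\ref{fact:pull} there is $c$ such that
\[
g_j=g|_{\rho_\theta(V_j)}\cup\{\rho_\theta(v)\mapsto c\}\in\cG_\theta\qquad(j=1,2).
\]
If $v$ is visible, put $a=c$. If it is hidden, then $c\in D_y$, and we take any $a\in D^{\sigma(c)}_v$. In both cases $(\theta,g_j)$ is a witness for $h|_{V_j}\cup\{v\mapsto a\}$.

Now let $v$ be hidden in the interior of $\cP_\ell$, and let this interior meet $U$. Put $b=g(\theta(\ell))$ and let $V_j'$ be the part of $V_j$ in the interior. By (W2), $h$ is a $\sigma(b)$-assignment on $V_1'\cup V_2'$, so this set has at most $k$ nodes.

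If both $V_j'$ have fewer than $k$ nodes, then (S2) for $\sigma(b)$-assignments gives $a$ such that both maps $h|_{V_j'}\cup\{v\mapsto a\}$ are $\sigma(b)$-assignments. Then $(\theta,g)$ is a witness for both maps $h|_{V_j}\cup\{v\mapsto a\}$.

Otherwise we may assume that $|V_1'|=k$. Then $V_1=V_1'$ and $V_2'=\emptyset$, and $h|_{V_1}$ is a $\sigma(b)$-assignment. Claim~\ref{claim:star} gives $a\in D^{\sigma(b)}_v$ with $h|_{V_1}\cup\{v\mapsto a\}\in\cG$, possibly witnessed by a different contraction. Since $\{v\mapsto a\}$ is a $\sigma(b)$-assignment, the old pair $(\theta,g)$ is a witness for $h|_{V_2}\cup\{v\mapsto a\}$.
\end{proof}

Thus $\cP[H]$ is good. This completes the proof of Proposition~\ref{prop:pebble}, and with it the proofs of Theorems~\ref{thm:tech} and~\ref{thm:main}.

\section{Recognizing templates of bounded width}\label{sect:meta}

In this section we prove Theorem~\ref{thm:meta}. Since $|L(X)|\le2^{|X|}\,(2^{|X|})!$, the structure $\tL(\tA)$ can be written down in doubly exponential time. We can then guess and verify a homomorphism to $\tB$. By Theorem~\ref{thm:main} the problem is in 2-NEXPTIME.

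For hardness we use tilings, as Larrauri~\cite{Larrauri} did for other algorithms. The input is a number $n\ge1$ in unary, a finite set $\Theta$ of tiles, relations $E_h,E_v\subseteq\Theta^2$ and a tile $t_0$. A \emph{tiling} is a map $t$ from the pairs $(p,q)$ with $0\le p,q<2^{2^n}$ to $\Theta$ such that $t(0,0)=t_0$ and, whenever defined,
\[
(t(p,q),t(p+1,q))\in E_h,\qquad (t(p,q),t(p,q+1))\in E_v .
\]
By the usual encoding of computations as tilings (see~\cite[section 6.1]{BGG}), deciding whether a tiling exists is 2-NEXPTIME-complete.

\subsection{Lists as Boolean functions}

Let $X_m=\{0,1,z_1,\neg z_1,\dots,z_m,\neg z_m\}$, viewed as a set of Boolean functions of $z_1,\dots,z_m$. Evaluation at $\alpha\in\{0,1\}^m$ is a map $e_\alpha\colon X_m\to X_0$. For $\lambda\in L(X_m)$ define a Boolean function $f_\lambda$ by letting $\{f_\lambda(\alpha)\}$ be the first singleton in $e_\alpha(\lambda)$.

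For $c\in\{0,1\}$ let $\eta_c\colon X_m\to X_{m-1}$ substitute $c$ for $z_m$. Let $Y$ be a separate copy of $X_{n+1}$, and let $\tau_c\colon X_{n+2}\to Y$ substitute $c$ for $z_1$ and lower the other indices by one. These maps are onto, and
\begin{equation}\label{eq:cofactor}
f_{\eta_c(\lambda)}(\alpha)=f_\lambda(\alpha,c),\qquad f_{\tau_c(\lambda)}(\alpha)=f_\lambda(c,\alpha).
\end{equation}

We read a Boolean function of $j$ arguments as a number with $2^j$ binary digits. The arguments give the position of a digit, the last argument being the most significant. A function $f$ of $n+1$ arguments \emph{encodes} the pair $p=f(0,\cdot)$, $q=f(1,\cdot)$. A function of $m\ge2$ arguments also has four \emph{tracks}
\[
p=f(0,0,\cdot),\quad q=f(0,1,\cdot),\quad p'=f(1,0,\cdot),\quad q'=f(1,1,\cdot).
\]
For $m\le2$ the \emph{state} $s_m(f)$ of an $m$-ary function is $f$ itself. For $m>2$ it records which tracks consist of zeros only, which consist of ones only, and which ordered pairs $(u,v)$ of tracks satisfy $v=u$ or $v=u+1$. So $s_m$ takes values in a set $\Sigma_m$ of bounded size, and there are explicit maps $\delta_m\colon\Sigma_{m-1}^2\to\Sigma_m$ with
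\begin{equation}\label{eq:state}
s_m(f)=\delta_m\bigl(s_{m-1}(f(\cdot,0)),\,s_{m-1}(f(\cdot,1))\bigr).
\end{equation}
Indeed, for $m>2$ the tracks of $f(\cdot,0)$ and $f(\cdot,1)$ are the lower and upper halves of the tracks of $f$. We have $v=u+1$ in exactly two situations. Either the upper halves are equal and the lower halves are consecutive, or the upper halves are consecutive, the lower half of $u$ consists of ones and that of $v$ of zeros.

\subsection{The template}

The universe of $\tA$ is the disjoint union of $X_0,\dots,X_{n+2}$ and $Y$. The universe of $\tB$ is the disjoint union of $\Sigma_0=\{0,1\},\Sigma_1,\dots,\Sigma_{n+2}$ and $\Theta$. There are three kinds of relations.
\begin{itemize}
\item $N$ is the graph of negation, on $X_0$ in $\tA$ and on $\Sigma_0$ in $\tB$.
\item For $1\le m\le n+2$,
\[
R_m^\tA=\{(u,\eta_0(u),\eta_1(u)):u\in X_m\},\qquad
R_m^\tB=\{(\delta_m(s,s'),s,s'):s,s'\in\Sigma_{m-1}\}.
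\]
\item $E^\tA=\{(u,\tau_0(u),\tau_1(u)):u\in X_{n+2}\}$. The relation $E^\tB$ consists of the triples $(s,t,t')\in\Sigma_{n+2}\times\Theta^2$ which satisfy three conditions. If $s$ records $p=q=0$, then $t=t_0$. If $s$ records $(p',q')=(p+1,q)$, then $(t,t')\in E_h$. If $s$ records $(p',q')=(p,q+1)$, then $(t,t')\in E_v$.
\end{itemize}
Both structures are computable in polynomial time. Sending $u\in X_m$ to $s_m(u)$, and all of $Y$ to $t_0$, is a homomorphism $\tA\to\tB$. For $R_m$ this is~\eqref{eq:state}. For $E$ note that the tracks of $z_1$ and $\neg z_1$ satisfy both $p\ne p'$ and $q\ne q'$, while those of the other $u\in X_{n+2}$ satisfy $(p,q)=(p',q')$. So $(\tA,\tB)$ is a template.

In $\tL(\tA)$ the relation $N$ pairs each list over $X_0$ with its image under negation. The relation $R_m$ consists of the triples $(\lambda,\eta_0(\lambda),\eta_1(\lambda))$ with $\lambda\in L(X_m)$, and $E$ of the triples $(\lambda,\tau_0(\lambda),\tau_1(\lambda))$ with $\lambda\in L(X_{n+2})$. By Theorem~\ref{thm:main}, the next claim finishes the proof of Theorem~\ref{thm:meta}.

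\begin{claim}
A tiling exists if and only if $\tL(\tA)\to\tB$.
\end{claim}

\begin{proof}
Given a tiling $t$, send $\lambda\in L(X_m)$ to $s_m(f_\lambda)$, and $\lambda\in L(Y)$ to $t(p,q)$, where $f_\lambda$ encodes $(p,q)$. The other lists occur in no relation and can be sent anywhere. This map preserves $N$, and by~\eqref{eq:cofactor} and~\eqref{eq:state} it preserves $R_m$ and $E$.

Conversely, let $\xi\colon\tL(\tA)\to\tB$ be a homomorphism. Negation exchanges the two lists with head $X_0$, so there is $\kappa\in\{0,1\}$ such that $\xi(\lambda)=f_\lambda\oplus\kappa$ for both. Induction on $m$, using $R_m$, gives
\begin{equation}\label{eq:forced}
\xi(\lambda)=s_m(f_\lambda\oplus\kappa)\qquad\text{for every list $\lambda$ with head $X_m$.}
\end{equation}

Call a subset of $Y$ \emph{odd} if it contains exactly one of the constants $0,1$, and \emph{even} otherwise. For each pair $(p,q)$ we define a list $\lambda_{p,q}$ with head $Y$. It enumerates the sets by decreasing size. Among the sets of one size the odd ones come first, and the even ones follow in an order independent of $(p,q)$. The sets $e_\alpha^{-1}(0)$ and $e_\alpha^{-1}(1)$ are odd, pairwise distinct and all of size $n+2$. We can therefore order the odd sets so that $f_{\lambda_{p,q}}\oplus\kappa$ encodes $(p,q)$.

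For any two pairs there is a list $\Lambda$ with head $X_{n+2}$ such that $\tau_0(\Lambda)=\lambda_{p,q}$ and $\tau_1(\Lambda)=\lambda_{p',q'}$. To see this, give $0,1,z_1,\neg z_1$ weight $\frac12$ and the other elements of $X_{n+2}$ weight $1$. Then $\tau_c^{-1}(S)$ has weight $|S|$. We have $\tau_0^{-1}(S)=\tau_1^{-1}(S')$ exactly when $S=S'$ and this set is even. Let $\Lambda$ enumerate the nonempty sets by decreasing weight, and those of one weight as follows:
\begin{enumerate}
\item the $\tau_0$-preimages of odd sets, in the order of $\lambda_{p,q}$;
\item the $\tau_1$-preimages of odd sets, in the order of $\lambda_{p',q'}$;
\item the preimages of even sets, in their fixed order;
\item the remaining sets.
\end{enumerate}
By~\eqref{eq:order} this list has the required images.

By~\eqref{eq:cofactor} the tracks of $f_\Lambda\oplus\kappa$ are $p,q,p',q'$, and by~\eqref{eq:forced} its state is $\xi(\Lambda)$. Since $(\xi(\Lambda),\xi(\lambda_{p,q}),\xi(\lambda_{p',q'}))\in E^\tB$ for every choice of the two pairs, the map $t(p,q)=\xi(\lambda_{p,q})$ is a tiling.
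\end{proof}

\end{document}
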